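# THE RICCI FLOW NEAR KÄHLER METRICS ON ELLIPTIC SURFACES

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Preliminaries
3. Estimates
4. Generalized Kähler–Einstein metrics and limits of the flow
5. Convergence
6. Generalizations and problems

## 1 Introduction

Hamilton's Ricci flow [Ha1] led to the geometrization of three-manifolds [Pe], and one would like it to produce canonical geometries on four-manifolds as well. Most of what is known about its long time behavior in dimension four concerns Kähler metrics. Cao [Ca], Tsuji [Ts] and Tian–Zhang [TiZh] treated minimal surfaces of Kodaira dimension zero and two. Song and Tian [ST1] discovered that in Kodaira dimension one the flow collapses the elliptic fibres and converges to a generalized Kähler–Einstein metric on the base. The scalar curvature of this flow is bounded [ST2], and the convergence holds in the Gromov–Hausdorff topology [STZ]. The corresponding picture for semi-ample canonical bundles is now established in all dimensions [HLT, LTZ].

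These results rest on the reduction of the flow to a scalar Monge–Ampère equation, which is lost under an arbitrarily small non-Kähler perturbation. They leave open whether the Song–Tian picture describes an open set of Ricci flows. Stability under Riemannian perturbations is known for many Kähler–Einstein metrics [Se, DWW], for some collapsed solitons with bounded curvature [Kn], and for the blowdown soliton [KiOz]. Noncollapsed immortal flows with unbounded normalized curvature are studied in [DeOz, Lo2]. On an elliptic surface with positive Euler number, collapse and curvature blow-up occur together. In this paper we prove that the Song–Tian picture is nevertheless stable, and that the perturbed flow becomes Kähler exponentially fast.

Let $X$ be a minimal Kähler surface of Kodaira dimension one, $\pi:X\to\Sigma$ its elliptic fibration, and $M$ the underlying oriented four-manifold. If $\tau$ is the period of the fibres, put $\omega_{WP}=-i\partial\bar\partial\log\operatorname{Im}\tau$. The canonical metric of [ST1] satisfies $Ric(\omega_{can})=-\omega_{can}+\omega_{WP}$ away from the singular fibres. We write $d_{can}$ for its length metric on $\Sigma$. Consider the normalized Ricci flow
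$$\partial_tg=-2Ric(g)-2g,\qquad g(0)=g_0. \tag{1.1}$$

**Theorem 1.1.** *Suppose that the $j$-invariant of $\pi$ is not constant, and let $\tilde g_0$ be any Kähler metric on $X$. There is $\varepsilon_0>0$ such that for every smooth Riemannian metric $g_0$ on $M$ with*
$$(1-\varepsilon_0)\tilde g_0\le g_0\le(1+\varepsilon_0)\tilde g_0,$$
*the flow (1.1) exists for all $t\ge0$ and has the following properties.*

1. *The scalar curvature, the self-dual Weyl curvature and the diameter are uniformly bounded. The quantity $e^{2t}\operatorname{Vol}(g(t))$ has a positive limit, and $\max|Rm|\ge ce^t$ for some $c>0$.*
2. *There are $g(t)$-orthogonal almost complex structures $J(t)$ with $|\nabla J|\le Ce^{-\gamma t}$ on all of $M$, where $\gamma>0$ depends only on $X$.*
3. *As $t\to\infty$, $(M,g(t))$ converges in the Gromov–Hausdorff topology to a compact Riemann surface $\Sigma_\infty$ homeomorphic to $\Sigma$, with the length metric of a Kähler metric $\omega_\infty$. This metric is smooth outside a finite set $S$, and as currents*
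$$Ric(\omega_\infty)=-\omega_\infty+\omega_{WP}+2\pi\sum_{p\in S}b_p[p],\qquad 0\le b_p<1.$$
*Here $\omega_{WP}$ is induced by a nonconstant period map on $\Sigma_\infty\setminus S$ with monodromy in $SL_2(\mathbb Z)$. The limit tends to $(\Sigma,d_{can})$ as $g_0\to\tilde g_0$ uniformly.*
4. *If $\pi$ has no multiple fibres, then $\omega_\infty$ is the canonical metric of a minimal elliptic surface $X_\infty\to\Sigma_\infty$ diffeomorphic to $X$.*

Singular fibres of every type are allowed, and $g_0$ is not assumed to have any symmetry. A minimal elliptic surface with positive Euler number deforms to a Kähler one with nonconstant $j$-invariant [FrMo]. This gives the following.

**Corollary 1.1.** *Every smooth four-manifold underlying a minimal complex surface of Kodaira dimension one and positive Euler number carries a nonempty $C^0$-open set of metrics whose Ricci flows are immortal and collapse, with unbounded curvature, to generalized Kähler–Einstein metrics on Riemann surfaces.*

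Examples are the simply connected surfaces $E(n)$, $n\ge3$, and the Dolgachev surfaces. By the Hitchin–Thorpe theorem they admit no Einstein metric. To our knowledge, Theorem 1.1 is the first stability theorem, under arbitrary perturbations of the metric, for an immortal Ricci flow that collapses with unbounded curvature.

The proof uses no model for the regions of large curvature. We evolve an almost complex structure and a system of almost holomorphic pluricanonical sections along with the metric. These sections replace the Kähler potential. Their equations involve only the curvature of $\Lambda^+$, so the large tensor $W^-$ does not enter the basic estimates. This reduces the problem to a linear one on the base curve. The linear equations have growing modes, which we exclude by applying Stokes' theorem on the collapsing tori.

## 2 Preliminaries

### 2.1 The Kähler–Ricci flow on minimal elliptic surfaces

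Fix $\ell\ge2$ such that a basis $s=(s_0,\dots,s_N)$ of $H^0(X,K_X^\ell)$ has no base points and defines $\pi:X\to\Sigma\subset\mathbb P^N$. Put $\chi=\ell^{-1}i\partial\bar\partial\log\sum|z_j|^2$. Let $\tilde g(t)$ be the solution of (1.1) starting at $\tilde g_0$. The volume form $\tilde\Omega=|s|^{2/\ell}dV$ does not depend on $t$. By [ST1], the canonical metric is given by the unique bounded solution of
$$\omega_{can}=\chi+i\partial\bar\partial\varphi=e^\varphi\,\pi_*\tilde\Omega, \tag{2.1}$$
and $\omega_{can}/\chi\in L^p$ for some $p>1$.

**Theorem 2.1** ([ST2, STZ]). *There is $\Lambda$ such that $\tilde\sigma=e^{-\ell t}s$ satisfies $2/\Lambda\le|\tilde\sigma|\le\Lambda/2$ and $|\nabla\tilde\sigma|\le\Lambda/2$ for all $t$. Moreover*
$$\tilde\eta(t):=\sup_{x,y}|d_{\tilde g(t)}(x,y)-d_{can}(\pi x,\pi y)|\to0\quad\text{as }t\to\infty.$$

Since $|\tilde\sigma|^{-2/\ell}=e^{2t}dV/\tilde\Omega$, the first assertion restates the volume estimate, Schwarz lemma and gradient estimate of [ST2]. The second is the Gromov–Hausdorff convergence of [STZ, LTZ]. It is realized by $\pi$, because the local convergence of [TWY] gives a 1-Lipschitz map of $(\Sigma,d_{can})$ onto any limit, and such a map between isometric compact spaces is an isometry.

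### 2.2 A coupled flow

Let $g(t)$ be any solution of (1.1) on $M$. Let $D_t$ be the time derivative corrected by Uhlenbeck's trick, so that $D_tg=0$, and put $\Box=D_t-\Delta$. We write $V$ for the volume and $\operatorname{Av}u=V^{-1}\int_Mu\,dV$.

A section $\omega$ of $\Lambda^+$ with $|\omega|^2=2$ determines an orthogonal almost complex structure $J$. It gives a splitting $\Lambda^+_{\mathbb C}=\mathbb C\omega\oplus K\oplus\bar K$, where $K=\Lambda^{2,0}$. We equip $K$ with the projected connection in space and time, and denote its spatial curvature by $i\rho$. In the Kähler case $\rho$ is the Ricci form.

We evolve $\omega$ and a section $\sigma$ of $K^\ell\otimes\mathbb C^{N+1}$ by
$$\Box\omega=\tfrac12|\nabla\omega|^2\omega,\qquad\Box\sigma=\ell\sigma. \tag{2.2}$$
The first equation is the harmonic flow of almost complex structures (cf. [HeLi, FoSa]). The Kähler forms of $\tilde g(t)$, together with $\tilde\sigma$, solve (2.2).

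For $g_0$ near $\tilde g_0$, take $\omega(0)$ to be the normalized self-dual part of the Kähler form, and $\sigma(0)$ the projection of $s$ to $K^\ell\otimes\mathbb C^{N+1}$. The solution depends continuously on $g_0$ on bounded time intervals. It exists as long as $Rm$ and $\nabla\omega$ stay bounded. Define
$$\nabla\omega=\alpha+\bar\alpha,\quad\alpha\in T^*_{\mathbb C}\otimes K,\qquad\beta=\nabla^{0,1}\sigma,\qquad E=(\alpha,\beta),\qquad G=|\alpha|^2+|\nabla\sigma|^2.$$
We write $\Psi$ for any universal linear expression in $\nabla\alpha$ and $\alpha*\alpha$. For a bundle-valued 1-form $u$, put $(\rho\cdot u)_j=\rho_{jk}u_k$.

**Lemma 2.1.** *We have*
$$\Box\alpha=\alpha+2i\rho\cdot\alpha+\alpha*\alpha*\alpha, \tag{2.3}$$
$$\Box\nabla\sigma=(\ell+1)\nabla\sigma+2i\ell\rho\cdot\nabla\sigma+\alpha*\Psi*\sigma, \tag{2.4}$$
$$\Box\beta=(\ell+1)\beta+2i\ell\rho\cdot\beta+\alpha*\nabla^2\sigma+\Psi*\nabla\sigma+\alpha*\Psi*\sigma, \tag{2.5}$$
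$$\rho=Ric(J\cdot,\cdot)+\Psi, \tag{2.6}$$
$$D_t\sigma=\tfrac\ell2(R+2)\sigma+2\operatorname{div}\beta+\alpha*\nabla\sigma+\Psi*\sigma. \tag{2.7}$$

*Proof.* For a section $u$ of a bundle with space-time curvature $F$, commuting derivatives gives
$$\Box\nabla_ju=\nabla_j\Box u+\nabla_ju+2F_{jk}\nabla_ku+(F_{tj}-\nabla_kF_{kj})u.$$
On tensor bundles the last term vanishes, by the variation formula for the Christoffel symbols and the second Bianchi identity. Take $u=\omega$ and project to $K$. Passing to the projected connection changes only cubic terms, so we get (2.3).

The curvature of $K$ is the projection of that of $\Lambda^+$, plus a term quadratic in the space-time derivative of $\omega$. The remaining part of the spatial curvature of $\Lambda^+$ is determined by $F\omega=d^\nabla\nabla\omega=\Psi$. Also $D_t\omega=\Psi$. Hence $F_{tj}-\nabla_kF_{kj}=\alpha*\Psi$ on $K$, which gives (2.4).

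The linear map $Rm\mapsto Rm(\omega)-Ric(J\cdot,\cdot)$ vanishes on algebraic curvature tensors of Kähler type. It therefore factors through $F\omega$, and this proves (2.6). In particular $\rho$ commutes with $J$ up to $\Psi$.

Now use $2\beta=\nabla\sigma+i\nabla\sigma\circ J$. Applying $\Box$ gives (2.5). Taking the divergence and using (2.6) gives (2.7). ∎

Where $\sigma\neq0$ we have a map $f=[\sigma]:M\to\mathbb P^N$, and $K^\ell\cong f^*\mathcal O(1)$. Let $P$ be the nearest point projection from a tubular neighborhood onto $\Sigma$. Fix a small $C^\infty$-neighborhood of $\tilde g_0$ whose flows are uniformly controlled on $[0,2]$. Put $\gamma=\frac12\min(c_0,1)$, where $c_0$ is the constant of Lemma 5.2, which is defined in terms of $\omega_{can}$ and $\omega_{WP}$ alone.

**Definition 2.1.** Let $0<\epsilon\le\eta$ be small and put $\delta(t)=\epsilon e^{-\gamma t}$. A solution is *admissible* on $[0,T]$, $T\ge2$, if $g_0$ lies in the fixed neighborhood, $\|g_0-\tilde g_0\|_{C^2}\le\epsilon$, and the following hold on $[0,T]$.

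- **(A1)** $\Lambda^{-1}\le|\sigma|\le\Lambda$ and $G\le\Lambda^2$.
- **(A2)** $|E|\le\delta(t)$.
- **(A3)** $\operatorname{dist}(f,\Sigma)\le\eta$ and $|d_{g(t)}(x,y)-d_{can}(Pfx,Pfy)|\le\eta+\tilde\eta(t)$.

We will show that these conditions persist for all time. Unless stated otherwise, constants $C,c$ are independent of $\epsilon$, $\eta$, $T$ and the solution.

### 2.3 Collapsing with bounded curvature

Let four-manifolds $M_n$ collapse to a pointed Gromov–Hausdorff limit. Let $U$ be a connected open subset of the limit, over whose compact subsets the curvature and its derivatives are uniformly bounded. We use the following facts from [Fu1, Fu2, CFG]; see [Lo1] for their use in Ricci flow. Subsequences are taken without comment.

**(C1)** The metrics pulled back by exponential maps converge smoothly on balls of definite size. We call the limits *local covers*. The space $U$ is locally the quotient of a local cover by a pseudogroup of isometries. Its Lie algebra $\mathfrak n$ is nilpotent of dimension $4-\dim U$, and all orbits have positive dimension. Tensors with bounded derivatives converge to invariant tensors. The limit of the normalized volume measures has density proportional to the volume element of the orbits.

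**(C2)** If all orbits are two-dimensional and invariantly oriented, then $U$ is an orbifold. Over compact subsets of its smooth part, the $M_n$ are torus bundles whose lifted fibres converge to the orbits. Over a disc, the fundamental group of the fibre is identified with a lattice $\Gamma_n\subset\mathfrak n$. The class $\xi\in\Gamma_n$ has length $(1+o(1))|\xi|$ in each fibre, and the holonomy of the short generators tends to the identity.

We call a local cover *semi-flat* if it is Kähler and $\mathfrak n$ is spanned by commuting holomorphic Killing fields $\xi_1,\xi_2$ whose orbits are complex curves. The function $\omega(\xi_1,\xi_2)$ is then constant, and we normalize it to be $1$. We have $\xi_2=\tau\xi_1$, where $\tau$ is holomorphic on the quotient curve. The orbits are totally geodesic exactly where $d\tau=0$.

Let $\omega_B$ be the quotient metric. If $\Theta$ is an invariant holomorphic 2-form and $\iota_{\xi_1}\Theta=\phi\,dz$, then
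$$|\xi_1|^{-2}=\operatorname{Im}\tau,\qquad|\Theta|^2\omega_B=\mathrm{const}\cdot|\phi|^2\operatorname{Im}\tau\;i\,dz\wedge d\bar z. \tag{2.8}$$
Applying $i\partial\bar\partial\log$ gives
$$\rho=Ric(\omega_B)-\omega_{WP}=\tfrac12R\,\omega_B,\qquad2|Ric|^2=R^2. \tag{2.9}$$
The $(1,0)$-form $\zeta=-\iota_{\xi_2}\omega+\tau\,\iota_{\xi_1}\omega$ vanishes on horizontal vectors. Since the forms $\iota_{\xi_j}\omega$ are closed,
$$\bar\partial\zeta=\frac{\bar\zeta\wedge d\tau}{2i\operatorname{Im}\tau}. \tag{2.10}$$

## 3 Estimates

In §3.1–3.3 we assume only that (A1) holds on $[0,T)$ with $2\Lambda$ in place of $\Lambda$.

### 3.1 The scalar curvature estimate

The next lemma adapts the maximum principle argument of [ST1, ST2]. Put $H^2=|\nabla\alpha|^2+|\nabla^2\sigma|^2$.

**Lemma 3.1.** *We have*
$$|\rho|+|Ric|+|W^+|\le C(1+H),\qquad\Box G\le-H^2+C,\qquad\big|\Box|\sigma|^2\big|\le C. \tag{3.1}$$
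*Moreover*
$$|R|+|W^+|\le C,\quad\operatorname{Av}(|Ric|^2+|\rho|^2)\le C,\quad\int_M|Rm|^2\le C(1+V),\quad\int_{t-1}^t\operatorname{Av}H^2\le C.$$

*Proof.* The curvature of $\Lambda^+$ consists of the blocks $\mathcal R^+=W^++R/12$ and $\mathring{Ric}$ of the curvature operator. It is bounded by $C(|\rho|+|\nabla\alpha|+|\alpha|^2)$. Also $|\rho||\sigma|\le C|\nabla^2\sigma|$. With (2.2)–(2.4) this proves (3.1).

By [Ha2], the reaction terms in the equation for $\mathcal R^+$ involve only $\mathcal R^+$ and $\mathring{Ric}$. Thus $\Box|\mathcal R^+|\le C(1+H^2)$. For large $C'$, the function $u=|\mathcal R^+|+C'G$ satisfies $\Box u\le-cu^2+C$, and so it is bounded.

Since $c_1^2(X)=0$, we have $\int(2|W^+|^2+R^2/24-|\mathring{Ric}|^2/2)=0$. This bounds $Ric$ and $\rho=Rm(\omega)+\alpha*\alpha$ in $L^2$. The Gauss–Bonnet formula then bounds $Rm$. The last estimate follows by integrating the inequality for $G$. ∎

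### 3.2 The curvature scale

Suppose that $\lambda\le1$ and $|Rm|\le\lambda^{-2}$ on $B_t(x,\lambda)\times[t-\lambda^2,t]$. Then at $(x,t)$
$$|\nabla^jRm|\le C_j\lambda^{-2-j},\qquad|\nabla^jRic|\le C_j\lambda^{-1-j}. \tag{3.2}$$
The first bound is Shi's estimate, and the second is the improvement for bounded scalar curvature in [Wa, BaZh]. No volume bound is needed. Indeed, after pulling back by the exponential map, integrating $\Box R=2|Ric|^2+2R$ against a cutoff bounds $Ric$ in $L^2$. One then applies interior estimates to the linear equation satisfied by $Ric$.

The following is a version of the backward pseudolocality theorem of Bamler and Zhang [BaZh] for our collapsing setting. Embed $\mathbb P^N$ in a Euclidean space. For each integer $k\ge2$ solve
$$\Box\Phi_k=k(f-\Phi_k),\qquad\Phi_k(0)=f(0).$$
For a constant $\lambda_k>0$ put
$$r_k(p,t)=\min\Big\{\lambda_k,\ \min_{y\in M}\big(|Rm|^{-1/2}(y,t)+|p-\Phi_k(y,t)|\big)\Big\}.$$

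**Lemma 3.2.** *We have $|\Phi_k-f|\le C_0/k$ and $|\nabla\Phi_k|\le C_0$. If $\lambda_k$ is small enough, $t\ge1$ and $r_k(\Phi_k(x,t),t)\ge\lambda$, then*
$$|Rm|\le4\lambda^{-2}\quad\text{on }B_t(x,c\lambda)\times[t-4\lambda^2,t]. \tag{3.3}$$
*The constants $C_0$ and $c$ do not depend on $k$.*

*Proof.* Drop the index $k$ from $\Phi$ and $r$. By (2.2), $|\nabla f|+|\Box f|\le C$ and $|\nabla^2f|\le C(1+H)$. The maximum principle gives the bound for $\Phi-f$. Next,
$$\Box|\nabla\Phi|^2=-2|\nabla^2\Phi|^2+(2-2k)|\nabla\Phi|^2+2k\langle\nabla\Phi,\nabla f\rangle,$$
$$\Box\Delta\Phi=2\langle Ric+g,\nabla^2\Phi\rangle+k\Delta(f-\Phi).$$
The first equation bounds $|\nabla\Phi|$. By (3.1), for large $C'$,
$$\Box(|\Delta\Phi|+|\nabla\Phi|^2+C'G)\le-|\nabla^2\Phi|^2+C(k).$$
So $\Delta\Phi$ is bounded, and $|\partial_t\Phi|\le C_k$.

We claim that $r$ is $L$-Lipschitz in $t$, where $L=C_k+C_1$. The constant $C_1$ is fixed below, and $\lambda_k$ is then chosen with $L\lambda_k\le1/40$ and $r\equiv\lambda_k$ for $t\le1$. Since $r$ is 1-Lipschitz in $p$ and $|Rm|^{-1/2}\ge r\circ\Phi$, the claim implies (3.3). It does so even with an additive error of $\lambda/10$ in the Lipschitz inequality. Hence, if the claim holds up to time $t_1$, then (3.3) holds slightly beyond $t_1$.

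At such a time suppose $r(p,t)<\lambda_k$. Let $y$ be a minimizer and put $\lambda=|Rm|^{-1/2}(y,t)$. The triangle inequality gives $r(\Phi(y,t),t)=\lambda$. Schematically $\partial_tRm=\nabla^2Ric+Ric*Rm+Rm$, so (3.2) and (3.3) give
$$\big|\partial_t|Rm|^{-1/2}\big|(y,t)\le C_1,$$
with $C_1$ independent of $L$ and $\lambda_k$. The locally Lipschitz function $r(p,\cdot)$ therefore has derivative at most $L$ in absolute value almost everywhere. This extends the claim beyond $t_1$. ∎

### 3.3 Extension of the flow

**Proposition 3.1.** *If $T<\infty$, then $Rm$ is bounded on $[0,T)$.*

This also follows from the general extension theorem for bounded scalar curvature in the recent preprint [Op]. We give an independent proof for our situation. The use of holomorphic spheres in the blow-up limit follows Fine and Yao [FiYa].

*Proof.* Otherwise $Q(t)=\max|Rm|\to\infty$ as $t\to T$. Call an immersed minimal two-sphere *special* if its normal Euler number is $-2$. Let $A(t)$ be the infimum of the areas of special spheres.

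Let $t_n\to T$ and $x_n\in M$. By (3.2), (3.3) and Perelman's noncollapsing theorem, $(M,Q(t_n)g(t_n),x_n)$ subconverges smoothly. The limit is a complete Ricci-flat Kähler surface with Euclidean volume growth and $Rm\in L^2$. Its universal cover is a finite cover, and is either $\mathbb C^2$ or a nonflat hyperkähler ALE space [BKN].

By [Kr], a space of the second kind contains a compact curve that is holomorphic for one of its complex structures, and every irreducible such curve is a smooth $(-2)$-sphere. Jacobi fields on this sphere are holomorphic sections of $\mathcal O(-2)$, so they vanish. By the implicit function theorem the sphere is a limit of special spheres. Taking $x_n$ at a maximum of $|Rm|$ gives $A\le C/Q$ near $T$. The monotonicity formula gives $A\ge c/Q$.

Let $Y$ be a special sphere of area at most $\frac32A(t)$, with $t$ near $T$. Its diameter is $O(Q^{-1/2})$, so some component $\sigma_j$ is bounded away from zero on it. The forms $\omega$ and $\sigma_j^{1/\ell}$ give an orthonormal frame of $\Lambda^+$ along $Y$ with bounded connection form $\mathcal A$.

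In this frame the self-dual part of the tangent plane is a map $\nu:Y\to S^2$. Up to sign, its degree is half the sum of the tangent and normal Euler numbers, which is zero. Since $Y$ is minimal, $\nu$ satisfies the covariant Cauchy–Riemann equation [EeSa]. Hence $|\bar\partial\nu|\le C$, and
$$\int_Y|d\nu|^2=2\int_Y|\bar\partial\nu|^2\le C\operatorname{Area}(Y). \tag{3.4}$$

Consider a sequence of such spheres at times $t_n\to T$, rescaled by $Q(t_n)$ and parametrized conformally. By (3.4), each nonconstant limit map or bubble [SaUh] has constant $\nu$. So it lifts to a holomorphic map onto a $(-2)$-sphere, whose area is at least $\lim Q(t_n)A(t_n)$. The factor $\frac32$ leaves room for only one such map, of degree one. After reparametrization the convergence is therefore smooth.

It follows that for $t$ near $T$ all these spheres are nondegenerate and have second fundamental form $O(Q^{1/2})$. Hence $A(t)$ is attained and continuous, and a minimizer $Y$ belongs to a smooth family of special spheres at nearby times. The derivative of the area in this family is $-\int_Y(\operatorname{tr}_YRic+2)$.

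Let $F=d\mathcal A+\mathcal A\wedge\mathcal A$ be the curvature of $\Lambda^+$. The block decomposition of the curvature operator shows that $\operatorname{tr}_YRic$ times the area form is a universal multiple of $\langle F,\nu\rangle|_Y$, up to $O(|\mathcal R^+|)$. Integration by parts and (3.4) give
$$\Big|\int_Y\operatorname{tr}_YRic\Big|\le C\int_Y(1+|d\nu|)\le CA(t).$$
Thus $\log A$ is Lipschitz up to time $T$. This contradicts $A\le C/Q$. ∎

By (3.1) and the maximum principle we obtain the following.

**Corollary 3.1.** *There is $h\in(0,1)$ such that a solution admissible on $[0,T]$ extends to $[0,T+h]$, where it satisfies (A1) with $2\Lambda$.*

### 3.4 Volume and heat kernel estimates

From now on the solution is admissible on $[0,T]$. Put
$$\Omega_t=e^{2t}|\sigma|^{2/\ell}dV,\qquad\mu_t=f_*\Omega_t,\qquad I(t)=-e^{2t}\int_MR\,dV.$$
All three are constant along the Kähler flow.

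**Lemma 3.3.** *For $s\le t\le T$ we have $C^{-1}\le e^{2t}V\le C$ and*
$$\|\mu_t-\mu_s\|_{(C^1)^*}+|I(t)-I(s)|\le C\delta(s),\qquad|2e^{2t}V-I(t)|\le C(\delta(t)+e^{-2t}).$$

*Proof.* By (2.3), (2.5) and (3.1),
$$\Box|E|^2\le-|\nabla E|^2+C(1+H)|E|^2. \tag{3.5}$$
Hence $\int_{t-1}^t\operatorname{Av}|\nabla E|^2\le C\delta(t)^2$. Since $\partial_tdV=-(R+4)dV$, equation (2.7) gives
$$|\partial_tf|+|\partial_t\log\Omega_t|\le C(|E|+|\nabla E|).$$
Integrating first bounds $|\log\int\Omega_t|$, and so bounds $e^{2t}V$ from both sides. It then gives the estimate for $\mu_t$.

Direct calculation gives
$$I'=e^{2t}\int_M(R^2-2|Ric|^2)\,dV,\qquad(e^{2t}V)'=I-2e^{2t}V.$$
By (2.6), $(R^2-2|Ric|^2)dV$ differs from $4\rho\wedge\rho$ by at most $C(1+H)(|E|+|\nabla E|)dV$. As $\int\rho\wedge\rho=0$, the Cauchy–Schwarz inequality gives $\int_{t-1}^t|I'|\le C\delta(t)$. The remaining estimates follow. ∎

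Let $\mathcal K$ be the heat kernel, $d\nu_{x,t;s}=\mathcal K(x,t;\cdot,s)\,dV_s$, and $\mathcal N$ the pointed Nash entropy. For an unnormalized four-dimensional flow with bounded scalar curvature, Bamler [Ba, Theorems 6.1, 7.1, 8.1] proves at bounded scales that
$$c\,r^4e^{\mathcal N_{x,t}(r^2)}\le\operatorname{Vol}B_t(x,r),\qquad\operatorname{Vol}B_t(x,Dr)\le C(D)\,r^4e^{\mathcal N_{x,t}(r^2)},$$
$$\mathcal K(x,t;y,t-r^2)\le Cr^{-4}e^{-\mathcal N_{x,t}(r^2)}.$$
Also $\mathcal N_{x,t}(r^2)$ is nonincreasing in $r$. Hein and Naber [HeNa] prove the Poincaré inequality
$$\int u^2d\nu_{x,t;s}-\Big(\int u\,d\nu_{x,t;s}\Big)^2\le C(t-s)\int|\nabla u|^2d\nu_{x,t;s}. \tag{3.6}$$
After rescaling, these apply to (1.1) on time intervals of bounded length.

**Lemma 3.4.** *Let $0<r\le1$. Then $\operatorname{Vol}B_t(x,r)\ge cr^4V$ for $1\le t\le T$, and $\mathcal K(x,t;y,t-r^2)\le Cr^{-4}/V$ for $1\le t\le T+h$. Moreover, for $1\le t\le T$,*
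$$\sup_M|E|^2(t)\le C\operatorname{Av}|E|^2(t-1). \tag{3.7}$$

*Proof.* For $t\le T$ the diameter is bounded by (A3). The upper volume bound then gives $\mathcal N\ge\log V-C$, and the first two estimates follow.

For $T<t\le T+h$, the reproduction formula gives $\mathcal K(x,t;\cdot,T-1)\le C/V$. By the definition and monotonicity of $\mathcal N$, we again get $\mathcal N\ge\log V-C$.

Finally $|\nabla G|\le CH$. For a small constant $\kappa>0$, (3.1) and (3.5) give
$$e^{-\kappa G}\Box(e^{\kappa G}|E|^2)\le-|\nabla E|^2-\kappa H^2|E|^2+C\kappa H|E||\nabla E|+C(1+H)|E|^2\le C'|E|^2.$$
The heat kernel bound now implies (3.7). ∎

### 3.5 An $\varepsilon$-regularity estimate

The next lemma plays the role of the Cheeger–Tian theorem [ChTi] for Einstein metrics. Collapsed limits of hyperkähler metrics are studied in [SuZh].

**Lemma 3.5.** *There is $\varepsilon_1>0$ with the following property. Suppose that $1\le t\le T$, that $|Rm|(y,t)=\lambda^{-2}$ with $\lambda\le\varepsilon_1$, and that $|Rm|\le16\lambda^{-2}$ on $B_t(y,\lambda/\varepsilon_1)\times[t-\lambda^2,t]$. Then $\int_{B_t(y,\lambda)}|Rm|^2\ge\varepsilon_1$.*

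*Proof.* Otherwise rescale a sequence of counterexamples to $\lambda=1$. By (3.2) it collapses with bounded curvature on larger and larger balls. On the local covers $\omega$ and $\sigma$ are parallel. So the covers are hyperkähler and $\mathfrak n$ acts triholomorphically. The cover at the base point is not flat.

A nonzero $\xi\in\mathfrak n$ has no zeros. Indeed, at a zero $\nabla\xi$ is a nonzero anti-self-dual form, hence invertible. Since $\operatorname{ad}\xi$ is nilpotent, all of $\mathfrak n$ would vanish there, contrary to (C1). The metric therefore has the Gibbons–Hawking form with respect to $\xi$. Its potential $u=|\xi|^{-2}$ is harmonic, and the metric is flat if $u$ is constant.

Let $m$ be the supremum of $|\nabla\log u|$ over all points and all $\xi\ne0$. It is finite, because the covers have uniform size and geometry. Passing to a limit of covers, we obtain a positive harmonic function $e^w$ on a Ricci-flat ball such that $|\nabla w|$ attains its maximum $m$ at the center. Since $\Delta w=-|\nabla w|^2$, Bochner's formula at the center gives
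$$0\ge|\nabla^2w|^2\ge m^4/4.$$
So $m=0$ and all the covers are flat, a contradiction. ∎

**Proposition 3.2.** *Let $g_n(t_n)$, $t_n\ge1$, be time slices of admissible solutions. After passing to a subsequence, there is a finite set $S\subset\mathbb P^N$ with the following property. Over each compact subset of $\mathbb P^N\setminus S$, the tensors $Rm$, $\omega$, $\sigma$, $E/\delta$ and all their derivatives are bounded independently of $n$.*

*Proof.* We may assume that for each $k$ the functions $r_{k,n}=r_k(\cdot,t_n)$ converge. Let $S_k$ be the zero set of the limit.

For $p\in S_k$, let $p_n$ minimize $r_{k,n}+r_{k,n}(p)^{1/2}|\cdot-p|$. Then $p_n\to p$. Moreover $p_n=\Phi_k(y_n)$, where $|Rm|^{-1/2}(y_n)=r_{k,n}(p_n)\to0$, and
$$r_{k,n}\ge r_{k,n}(p_n)-o(1)|\cdot-p_n|.$$
By (3.3), Lemma 3.5 applies at $y_n$. Distinct points $p$ give disjoint balls. By Lemmas 3.1 and 3.3, the number of points of $S_k$ is bounded independently of $k$.

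Consequently $S=\bigcap_k\{p\in\mathbb P^N:\operatorname{dist}(p,S_k)\le2C_0/k\}$ is finite. Over a neighborhood of any point outside $S$, (3.3) for a suitable $k$ bounds the curvature on parabolic balls of definite size. Now apply interior estimates to (2.2), after pulling back by the exponential map. For $E/\delta$ use (2.3) and (2.5), in which every term contains a factor $E$ or $\nabla E$. ∎

## 4 Generalized Kähler–Einstein metrics and limits of the flow

Consider time slices $g_n(t_n)$ of admissible solutions with $t_n\to\infty$. By Lemma 3.4 a subsequence converges to a compact length space $Z$. The maps $f_n$ converge to a Lipschitz map $f:Z\to\mathbb P^N$, and the measures $\mu_{t_n}$ converge to a measure $\mu$. We call these data a *limit*.

We have $V\to0$ and $E\to0$ along the sequence. The map $Pf$ is onto $\Sigma$, since otherwise $c_1(X)$ would be torsion.

### 4.1 The structure of limits

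**Lemma 4.1.** *Let $\eta$ be small. Suppose that $Pf$ is a bi-Lipschitz homeomorphism over some disc in $\Sigma$. After adding finitely many points to $S$, the following hold.*

1. *The map $f$ is a homeomorphism onto a smooth curve $\Sigma'$ isotopic to $\Sigma$. The local covers over $\Sigma'\setminus S$ are semi-flat, and $Z$ is the completion of $(\Sigma'\setminus S,\omega_B)$. The measures $e^{2t_n}dV$ converge on $Z$ to $a\omega_B$ for a constant $a>0$.*
2. *With $\varphi=-\ell^{-1}\log|\sigma|^2$, we have $\mu=ae^{-\varphi}\omega_B$ and $\rho=-\chi-i\partial\bar\partial\varphi$. As currents,*
$$Ric(\omega_B)=-\chi-i\partial\bar\partial\varphi+\omega_{WP}+2\pi\sum_{p\in S}b_p[p],\qquad0\le b_p<1. \tag{4.1}$$
3. *If $\tau$ is not constant, the collapsing tori have diameter $O(V^{1/2})$, locally uniformly on $\Sigma'\setminus S$. In this case $\tau$ may be taken to be a period map with monodromy in $SL_2(\mathbb Z)$.*

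*Proof.* Let $U$ be the component of $Z\setminus f^{-1}(S)$ that meets the preimage of the disc. It is two-dimensional, so $\mathfrak n=\mathbb R^2$. The local covers are Kähler and $\sigma$ is holomorphic on them. By unique continuation, $f$ is nowhere locally constant on $U$.

The orbits lie in the fibres of $f$, so generic orbits are complex curves. Since $\omega(\xi_1,\xi_2)$ is constant, this is true of all orbits. Thus the covers are semi-flat, $U$ is a complex orbifold curve, and the limit measure on $U$ is $a\omega_B$. Lemma 3.4 gives $a>0$, so $U$ has finite area.

The map $f:U\to\mathbb P^N\setminus S$ is proper and holomorphic. By the Remmert–Stein theorem, the closure of its image is an irreducible curve $\Sigma'$. By hypothesis, $U\to\Sigma'\setminus S$ has degree one and $\Sigma'$ is homologous to $\Sigma$. As $\eta\to0$, such curves converge to $\Sigma$ as cycles. So for small $\eta$ the curve $\Sigma'$ is smooth and isotopic to $\Sigma$, and $f$ identifies $U$ with $\Sigma'\setminus S$.

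Next we show that $U$ has full measure. Points of $\Sigma'$ have zero capacity. Hence for each $\kappa>0$ there is a smooth $\psi:\mathbb P^N\to[0,1]$, vanishing near $S$, with
$$\int_U(|\nabla\psi|^2+1-\psi)\,\omega_B<\kappa. \tag{4.2}$$
Let $\psi_n$ equal $\psi\circ f_n$ on the part of $M$ converging to $U$, and zero elsewhere. Put $u(x)=\int\psi_n\,d\nu_{x,t_n+h;t_n}$. By (3.6) and Lemma 3.4, for large $n$,
$$u(1-u)\le C\operatorname{Av}\big(|\nabla\psi_n|^2+\psi_n(1-\psi_n)\big)\le C\kappa.$$
As $M$ is connected, either $u\le C\kappa$ everywhere or $1-u\le C\kappa$ everywhere. Since $R$ is bounded, $\int\mathcal K\,dV(x)\ge c$. Integrating in $x$ gives $\operatorname{Av}\psi_n\le C\kappa$ or $\operatorname{Av}(1-\psi_n)\le C\kappa$. The first is impossible for small $\kappa$. Thus $U$ has full measure, and it is dense by Lemma 3.4.

The formulas for $\mu$ and $\rho$ now follow from the definitions. The function $w=\log(\omega_B/\chi)$ is bounded below, because $f$ is Lipschitz. Away from $S$ and the orbifold points, (2.9) gives
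$$i\partial\bar\partial(\varphi-w)=\omega_{WP}-\chi-Ric(\chi).$$
The excluded set is closed and countable. So $\varphi-w$ extends to a quasi-subharmonic function on $\Sigma'$, with atoms $2\pi b_p\ge0$. An orbifold point has $b_p\ge\frac12$, so there are finitely many, and we add them to $S$. Finiteness of the area gives $b_p<1$. This proves (4.1).

Near any point, the Riesz representation and Jensen's inequality give
$$e^{w/2}\le C\int|z-z'|^{-b}dm(z')$$
for some $b<1$ and some probability measure $m$. Integrating along segments shows that the length metric of $\omega_B$ is Hölder continuous on $\Sigma'$. The completion of $U$ is therefore homeomorphic to $\Sigma'$. It maps onto $Z$, with inverse $f$. This homeomorphism of length spaces is a local isometry off a finite set, hence an isometry.

For (3), suppose that the ratio of the two successive minima of $\Gamma_n$ tends to zero at one point. It then does so locally uniformly, and the shortest vector is well defined up to sign. Its normalized limit is a nonzero section $\pm\xi_1$ of $\mathfrak n$ over all of $\Sigma'\setminus S$. By (2.8), $|\xi_1|^{-2}$ is a positive harmonic function on $\Sigma'\setminus S$. It is therefore constant, and so is $\tau$.

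Thus, if $\tau$ is not constant, the ratio stays bounded below. The tori have area comparable to $V$, which gives the diameter bound. The lattices $V^{-1/2}\Gamma_n$ converge to a local system of lattices, which gives the period map. ∎

**Proposition 4.1.** *If $\eta$ is small enough, every limit satisfies the hypothesis of Lemma 4.1 and has nonconstant $\tau$.*

*Proof.* First consider a sequence with parameters $\eta_n\to0$. By (A3), $Z=(\Sigma,d_{can})$ and $f$ is the identity, so Lemma 4.1 applies. By Lemma 3.3, $\mu=\pi_*\tilde\Omega$. By (4.1), $\omega_{WP}=Ric(\mu)+\chi$ off $S$. So $\omega_{WP}$ is the Weil–Petersson form of $X$, and $\tau$ is not constant.

Choose a small closed disc avoiding $S$, the singular points of $\omega_{can}$ and the zeros of $d\tau$. Over it, the maps $Pf_n$ are uniformly nondegenerate submersions. Their fibres have diameter $O(V^{1/2})$ and second fundamental form bounded away from zero.

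Arguing by contradiction, we conclude that every sufficiently small $\eta$ has the following property. For each admissible slice with $t\ge1/\eta$ there is a $d_{can}$-ball of radius $\eta$ over which
$$d_{g(t)}(x,y)\le\eta^{-1}\big(d_{can}(Pfx,Pfy)+V^{1/2}\big),$$
and over which the fibres of $Pf$ are smooth, with second fundamental form of norm at least $\eta$.

Fix such an $\eta$ and pass to any limit. The first property gives the hypothesis of Lemma 4.1 on a smaller disc. The second shows that $\tau$ is not constant. ∎

From now on $\eta$ is fixed as in Proposition 4.1.

### 4.2 The limiting equation

**Proposition 4.2.** *In every limit $R\equiv-2$, and*
$$\omega_B=\chi+i\partial\bar\partial\varphi=a^{-1}e^\varphi\mu. \tag{4.3}$$
*In particular $(\Sigma',\omega_B)$ is determined by $\mu$, and $\varphi$ is determined by $\mu$ and $a$.*

*Proof.* The function $w=(R^2-2|Ric|^2)_+$ is bounded. By (2.9) it vanishes on the local covers of every limit. Hence $\operatorname{Av}w\to0$ as $t\to\infty$, uniformly among admissible solutions.

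The function $u=\max(-R-2,0)$ satisfies $\Box u\le Ru+w$ weakly. Therefore
$$\frac d{dt}\Big(e^{2t}\int u\,dV\Big)\le-2e^{2t}\int u\,dV+e^{2t}\int w\,dV,$$
and $\operatorname{Av}u\to0$ uniformly. Lemma 3.3 gives $\operatorname{Av}R\to-2$. Thus
$$\operatorname{Av}|R+2|\to0\quad\text{as }t\to\infty, \tag{4.4}$$
again uniformly. Now (2.9) and Lemma 4.1 give (4.3) off $S$. It holds across $S$ because $\varphi$ is bounded.

The curve $\Sigma'$ is the support of $\mu$. If $\varphi_1,\varphi_2$ are two bounded solutions of (4.3), then $(\varphi_1-\varphi_2)_+$ is subharmonic, hence constant. Integrating the equation shows that this constant is zero. ∎

## 5 Convergence

### 5.1 Two constraints

In §5.1 and §5.2 we consider limits along which also $\epsilon_n\to0$. Then $\mu=\pi_*\tilde\Omega$. By (2.1) and (4.3), the limit is $(\Sigma,\omega_{can})$.

Subscripts $\mathrm h$ and $\mathrm v$ denote the horizontal and vertical parts of a 1-form on the local covers. The Ricci tensor is $-1$ horizontally and $0$ vertically. Integrals of invariant quantities are taken over $\Sigma\setminus S$ with respect to $\omega_{can}$. Since the volume element of the orbits is constant, integration by parts is valid for invariant tensors with compact support in $\Sigma\setminus S$. The cutoffs (4.2) extend it to bounded tensors with derivative in $L^2$.

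By Proposition 3.2, $E/\delta$ converges to a smooth invariant pair $(\hat\alpha,\hat\beta)$ of norm at most one. Write $\hat\alpha=\alpha'+\alpha''$, with $\alpha'\in\Lambda^{1,0}\otimes K$ and $\alpha''\in\Lambda^{0,1}\otimes K$. Define a real 1-form $\theta$ by $\lim\delta^{-1}d\omega=\theta\wedge\omega$. The correspondence $\alpha''\mapsto\theta$ is parallel, is an isometry up to a constant factor, and exchanges horizontal and vertical parts.

**Lemma 5.1.**

1. *There is a bounded function $v$ on $\Sigma\setminus S$ with $\theta_{\mathrm h}=dv$.*
2. *There is a bounded invariant section $q$ of $K$ with $\alpha'_{\mathrm h}=\nabla^{1,0}q$. If $\hat\alpha=0$ and $q=0$, then $\hat\beta_{\mathrm v}=0$.*

*Proof.* Let $\phi$ be a closed 1-form with compact support in $\Sigma\setminus S$. Then $\int_M(Pf_n)^*\phi\wedge d\omega=0$. Dividing by $\delta V$ and passing to the limit gives $\int\phi\wedge\theta_{\mathrm h}=0$. By Poincaré duality $\theta_{\mathrm h}=dv$. The function $v$ is Lipschitz, hence bounded.

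For (2), work over a small disc in $\Sigma\setminus S$. Let $z$ be a local holomorphic function on $\mathbb P^N$ restricting to a coordinate on the disc. The level sets $\mathcal T$ of $z\circ f_n$ are tori converging to the orbits. Since $|\bar\partial(z\circ f_n)|\le C\delta$, their tangent planes are $C\delta$-close to complex lines. Define a section $q_n$ of $K$ by
$$\Theta|_{\mathcal T}=-\tfrac12\delta\,\langle\Theta,q_n\rangle\,\omega|_{\mathcal T}\qquad\text{for all }\Theta\in K.$$
It is locally bounded with all derivatives, and converges to an invariant section $q$.

Take $\Theta=\sigma_j^{1/\ell}$, where $\sigma_j$ does not vanish over the disc. This root is single-valued along the tori, because $\nabla\Theta$ is bounded and the short loops have holonomy close to the identity. As a 2-form it satisfies
$$d\Theta=\frac{\beta_j}{\ell\sigma_j}\wedge\Theta-\frac12\langle\Theta,\alpha\rangle\wedge\omega.$$
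Integration over the tori commutes with $d$. Divide this identity by $\delta$ times the area of one torus, integrate over the tori, and pass to the limit. With $\xi$ a vertical unit vector, we obtain
$$d\langle\Theta,q\rangle=\langle\Theta,\hat\alpha_{\mathrm h}\rangle-4i\,\frac{\hat\beta_j(\xi)}{\ell\sigma_j}\,\iota_\xi\Theta. \tag{5.1}$$

The right side does not depend on $z$. So the difference of two choices of $q$ pairs to a constant with each $\sigma_j^{1/\ell}$. As $f$ is not constant, this difference vanishes, and $q$ is globally defined.

Near a point of $S$ choose $j$ with $|\sigma_j|\ge c$. By (5.1), $|\langle\Theta,q\rangle|$ has bounded gradient there, so $q$ is bounded.

In the limit $\Theta$ is holomorphic and $\iota_\xi\Theta$ has type $(1,0)$. The $(0,1)$-part of (5.1) therefore reads $\nabla^{1,0}q=\alpha'_{\mathrm h}$. The last assertion is immediate from (5.1). ∎

### 5.2 Decay of the torsion

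**Lemma 5.2.** *There is $c_0>0$, depending only on $\omega_{can}$ and $\omega_{WP}$, such that*
$$\mathcal Q:=\int\Big(|\nabla\hat\alpha|^2-|\hat\alpha|^2-2\operatorname{Re}\langle i\rho\cdot\hat\alpha,\hat\alpha\rangle\Big)\ge c_0\int|\hat\alpha|^2.$$

*Proof.* We may assume $\nabla\hat\alpha\in L^2$. We have $i\rho\cdot\alpha'=\alpha'_{\mathrm h}$ and $i\rho\cdot\alpha''=-\alpha''_{\mathrm h}$. So $\mathcal Q=\mathcal Q'+\mathcal Q''$, where
$$\mathcal Q'=\int\big(|\nabla\alpha'|^2-|\alpha'|^2-2|\alpha'_{\mathrm h}|^2\big),\qquad\mathcal Q''=\int\big(|\nabla\alpha''|^2-|\alpha''_{\mathrm v}|^2+|\alpha''_{\mathrm h}|^2\big).$$
Since $\omega_{can}/\chi\in L^p$, the embedding $W^{1,2}(\Sigma)\subset L^2(\omega_{can})$ is compact. In particular the first nonzero eigenvalue $\lambda_1$ of $\omega_{can}$ is positive.

By Bochner's formula and Lemma 5.1(1), $\mathcal Q''$ is a fixed positive multiple of
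$$\int\big(|d\theta|^2+|d^*\theta|^2+|\theta_{\mathrm v}|^2\big)\ge\int\big((\Delta v)^2+|\theta_{\mathrm v}|^2\big)\ge\min(\lambda_1,1)\int|\theta|^2.$$

Let $q$ be a section of $K$ and $u$ a section of $\Lambda^{1,0}\otimes K$. The Bochner–Kodaira identities read
$$\int|\nabla^{1,0}q|^2=\int\big(|\nabla^{0,1}q|^2+|q|^2\big),\qquad\int|\nabla u|^2=\int\big(2|\nabla^{0,1}u|^2+|u|^2+|u_{\mathrm h}|^2\big). \tag{5.2}$$
Locally write $\alpha'=(u_1dz+u_2\zeta)\otimes\Theta$, with $\Theta$ invariant and holomorphic. By (2.10),
$$\nabla^{0,1}\alpha'=\Big(\bar\partial u_1\otimes dz+\bar\partial u_2\otimes\zeta+u_2\frac{\bar\zeta\otimes d\tau}{2i\operatorname{Im}\tau}\Big)\otimes\Theta. \tag{5.3}$$
The three terms are orthogonal. Hence
$$\mathcal Q'=\int\big(2|\nabla^{0,1}\alpha'_{\mathrm h}|^2-|\alpha'_{\mathrm h}|^2\big)+2\int|\nabla^{0,1}\alpha'_{\mathrm v}|^2.$$

For the horizontal part, Lemma 5.1(2) and (5.2) give $\|q\|\le\|\alpha'_{\mathrm h}\|$ in $L^2$. Therefore
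$$\|\alpha'_{\mathrm h}\|^2=-\int\langle\operatorname{div}\alpha'_{\mathrm h},q\rangle\le\|\nabla^{0,1}\alpha'_{\mathrm h}\|\,\|\alpha'_{\mathrm h}\|.$$
So the first integral in $\mathcal Q'$ is at least $\|\alpha'_{\mathrm h}\|^2$.

For the vertical part put $w=|\alpha'_{\mathrm v}|$ and $D=2\|\nabla^{0,1}\alpha'_{\mathrm v}\|^2$. Kato's inequality, (5.2) and the last term of (5.3) give
$$\int|\nabla w|^2\le D+\int w^2,\qquad\int_\Sigma w^2\,\omega_{WP}\le CD,$$
with $C$ universal. These inequalities imply $D\ge c\int w^2$. Otherwise the compact embedding would produce a nonzero $w$ with $\int w^2\omega_{WP}=0$. This is impossible, since $\omega_{WP}>0$ almost everywhere. ∎

**Proposition 5.1.** *Among admissible solutions, $\sup_M|E|(t)/\delta(t)\to0$ uniformly as $\epsilon\to0$ and $t\to\infty$.*

*Proof.* The notation $o(\cdot)$ refers to this joint limit. By (2.3) and (4.4),
$$\frac d{dt}\operatorname{Av}|\alpha|^2=-2\operatorname{Av}\big(|\nabla\alpha|^2-|\alpha|^2-2\operatorname{Re}\langle i\rho\cdot\alpha,\alpha\rangle\big)+o(\delta^2). \tag{5.4}$$
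Divide by $\delta^2$ and pass to a limit along any sequence. The preimage of a small neighborhood of $S$ has small relative volume. Since $|\alpha|\le\delta$ and $\operatorname{Av}|\rho|^2\le C$, it contributes arbitrarily little to the terms of order zero. Fatou's lemma applies to the gradient term. Lemma 5.2 thus gives
$$\frac d{dt}\operatorname{Av}|\alpha|^2\le-2c_0\operatorname{Av}|\alpha|^2+o(\delta^2).$$
As $\gamma<c_0$, we conclude that $\operatorname{Av}|\alpha|^2=o(\delta^2)$. Integrating (5.4) then gives $\int_{t-1}^t\operatorname{Av}|\nabla\alpha|^2=o(\delta^2)$.

Now $\hat\alpha=0$ in every limit. By (5.2) we get $q=0$, and by Lemma 5.1 the form $\hat\beta$ is horizontal. So $i\rho\cdot\hat\beta=-\hat\beta$. Equation (2.5) and the same limiting argument give
$$\frac d{dt}\operatorname{Av}|\beta|^2\le-2(\ell-1)\operatorname{Av}|\beta|^2+C\delta\operatorname{Av}\big((1+H)|\alpha|+|\nabla\alpha|\big)+o(\delta^2).$$
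By Lemma 3.1, the middle term has integral $o(\delta^2)$ over unit time intervals. Since $\gamma<\ell-1$, we get $\operatorname{Av}|\beta|^2=o(\delta^2)$. The proposition follows from (3.7). ∎

### 5.3 Proof of the main theorem

**Proposition 5.2.** *If $g_0$ is close enough to $\tilde g_0$ in $C^\infty$, the solution is admissible on $[0,\infty)$ for some $\epsilon\le\eta$.*

*Proof.* Suppose that this fails for a sequence $g_{0,n}\to\tilde g_0$. The Kähler solution satisfies (A1) and (A3) strictly and has $E=0$. By continuous dependence, we can choose $\epsilon_n\to0$ so slowly that the maximal times $T_n$ of admissibility tend to infinity. By Corollary 3.1 the solution continues past $T_n$. So equality occurs in one of (A1)–(A3) at time $T_n$.

For large $n$, Proposition 5.1 excludes equality in (A2). The slices at time $T_n$ converge to $(\Sigma,d_{can})$, with $f$ the identity. This excludes equality in (A3).

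By Lemma 3.3, the constant $a$ in (4.3) is the same as for the Kähler solution. So $\varphi$ is the same, and hence so are the limits of $|\sigma|$ and $|\nabla\sigma|$. These limits satisfy the bounds of Theorem 2.1. The functions $|\sigma|$ are uniformly Lipschitz, so the inequalities for $|\sigma|$ in (A1) are strict for large $n$.

Finally fix a small $s>0$ and apply the same reasoning at time $T_n-s$. It gives $\operatorname{Av}(G-\Lambda^2/4)_+\to0$ at that time. By (3.1) and Lemma 3.4,
$$G(x,T_n)\le\int G\,d\nu_{x,T_n;T_n-s}+Cs\le\Lambda^2/4+o(1)+Cs<\Lambda^2.$$
This is a contradiction. ∎

*Proof of Theorem 1.1.* If $g_0\to\tilde g_0$ uniformly, the flows exist on $[0,1]$, and $g(1)\to\tilde g(1)$ smoothly after pulling back by diffeomorphisms [Si, Bu]. We may therefore restart at time $1$ and assume that $g_0$ is $C^\infty$-close to $\tilde g_0$. Proposition 5.2 gives existence for all time, and (A2) gives (2).

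Part (1) follows from Lemmas 3.1 and 3.3 and from (A3). For the lower curvature bound, note that the Euler number $e(M)$ is positive because $j$ is not constant. The Gauss–Bonnet formula gives $e(M)\le CV\max|Rm|^2$.

By Lemma 3.3, $\mu_t$ converges as $t\to\infty$. By Proposition 4.2, all sequential limits of the flow then coincide with one space $(\Sigma_\infty,\omega_\infty)$. Its properties are given by Lemma 4.1, Proposition 4.1 and (4.3). By (A3) it is $\eta$-close to $(\Sigma,d_{can})$, and $\eta$ may be taken arbitrarily small. This proves (3).

Suppose now that there are no multiple fibres, so that $K_X=\pi^*L$ for a line bundle $L$ on $\Sigma$. The isomorphism $K^\ell\cong f^*\mathcal O(1)\cong(Pf)^*L^\ell$ has an $\ell$-th root at $t=0$. By homotopy it has one for every $t$. So $\sigma_j$ has a single-valued $\ell$-th root over any small ball on which $z_j\neq0$. Near $p\in S$ these roots converge to an invariant holomorphic 2-form $\Theta$ over a punctured disc, with $|\Theta|$ bounded above and below.

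Let $X_\infty\to\Sigma_\infty$ be Kodaira's relatively minimal elliptic surface with a section, associated with the limiting period map and lattices [Ko]. We may regard $\Theta$ as a holomorphic 2-form on $X_\infty$ over the punctured disc. By (2.8) it is square integrable, so it extends across the fibre over $p$.

For a local generator $\Theta'$ of $K_{X_\infty}$, the density on the right of (2.8) behaves like $|z|^{-2b'_p}$, up to a logarithmic factor, with $0\le b'_p<1$. Hence the holomorphic function $\Theta/\Theta'$ has order $b'_p-b_p<1$ at $p$. It is therefore a unit.

Thus the $\sigma_j$ extend to sections of $K_{X_\infty}^\ell$ without common zeros, and $\mu$ is a constant multiple of the push-forward of the associated volume form. So (4.3) is the equation (2.1) for $X_\infty$.

The curves $\Sigma_\infty$ and $\Sigma$ have the same genus and degree. By the canonical bundle formula, $X_\infty$ and $X$ have the same positive Euler number. Neither has multiple fibres, so they are diffeomorphic [FrMo]. This proves (4). ∎

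## 6 Generalizations and problems

1. When $\pi$ has multiple fibres, we expect the weights $b_p$ to be those of an elliptic surface with the same multiplicities. We have identified the limiting surface only when there are no multiple fibres.

2. The hypothesis on $j$ is used to keep the collapsing tori from degenerating in Lemma 4.1, and to obtain the spectral gap in Lemma 5.2. For isotrivial surfaces the quadratic form can have a kernel, and a Łojasiewicz inequality may be needed. The same issue arises for surfaces of general type with $H^2(X,T_X)\neq0$.

3. It would be interesting to know which metrics on an elliptic surface are attracted to the canonical ones. On $E(n)$, $n\ge3$, is every immortal solution of (1.1) with bounded scalar curvature and diameter asymptotically Kähler?
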